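\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\E{{\mathbb E}}
\def\P{{\mathbb P}} \def\Q{{\mathbb Q}}
\def\eps{\varepsilon}
\def\rad{\mathrm{rad}}
\def\SA{\text{ is SA}}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}

\begin{document}

\title{\Large\bf Long-range self-avoiding walk at and above\\
the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the strictly self-avoiding walk on $\Z^d$ with step weights decaying
like $|x|^{-d-\alpha}$, without any spread-out or weak coupling assumption. We prove
that the total weight of $n$-step walks is asymptotic to a multiple of $\mu^n$ if
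$d>2\alpha$, and to a multiple of $\mu^n(\log n)^{1/4}$ if $d=2\alpha\le 3$. In both
cases the infinite self-avoiding walk exists and, when $\alpha<2$, the rescaled walk
converges to a symmetric $\alpha$-stable process.
\end{abstract}

\section{Introduction}

Above its upper critical dimension the self-avoiding walk is expected to behave like
a random walk, and at that dimension it is expected to do so up to logarithmic
corrections, see \cite{MS}. For walks of finite range the upper critical dimension is
four. The lace expansion, introduced in 1985 by Brydges and Spencer \cite{BS}, was
used by Hara and Slade \cite{HS} to treat the nearest neighbor walk in dimensions
$d\ge5$, and by Lawler \cite{L89} to construct the infinite self-avoiding walk in high
dimensions. For $d=4$, Bauerschmidt, Brydges and Slade \cite{BBS} found the
logarithmic correction to the susceptibility of the weakly self-avoiding walk with
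small coupling.

For step weights of order $|x|^{-d-\alpha}$ with $\alpha\in(0,2)$, the predictions go
back to the 1972 paper of Fisher, Ma and Nickel \cite{FMN} on long-range $O(n)$ models.
With $n=0$, they say that the upper critical dimension is $2\alpha$ and that the
logarithmic correction at $d=2\alpha$ has exponent $1/4$. For $d>2(\alpha\wedge2)$,
mean-field exponents were obtained in \cite{HHS}, the scaling limit in \cite{He}, and
the asymptotics of the critical two-point function in \cite{CS}. These results use the
lace expansion and require the step distribution to be sufficiently spread out. The
recent approach to high dimensions in \cite{DMPS}, which avoids the lace expansion, is
also perturbative, as is the work \cite{Sl} on the weakly self-avoiding walk with $d$
slightly smaller than $2\alpha$. As far as we know, the predictions have remained open
for general step distributions when $d>2\alpha$, and for every step distribution when
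$d=2\alpha$.

The purpose of this paper is to find the growth of the partition function and the
scaling limit in the whole range $\alpha<2$, $d\ge2\alpha$, with no small parameter.

Let us describe the model. We fix a norm $|\cdot|$ on $\R^d$ and a probability
distribution $D$ on $\Z^d\setminus\{0\}$ with $D(x)=D(-x)$, subject to the following
condition.

\medskip\noindent
({\bf H}): There exist $\alpha>0$, $L>0$ and $\eps_0\in(0,1]$ such that
$$
D(x)=L|x|^{-d-\alpha}\big(1+O(|x|^{-\eps_0})\big),\qquad |x|\to\infty .
$$
Moreover, either $d>2\alpha$, or $d=2\alpha\le3$.
\medskip

An $n$-step self-avoiding walk is a sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ of
distinct points of $\Z^d$ with $\gamma_0=0$. Its weight is
$\prod_{i=1}^nD(\gamma_i-\gamma_{i-1})$. Let $Z_n$ be the sum of these weights, and let
$\Q_n$ be the probability measure obtained by dividing them by $Z_n$. Since
$Z_{n+m}\le Z_nZ_m$, the limit $\mu:=\lim Z_n^{1/n}\in(0,1]$ exists, and
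$a_n:=Z_n\mu^{-n}$ satisfies $1\le a_n=e^{o(n)}$.

\begin{defn}
We say that the infinite self-avoiding walk exists if there is a probability measure
$\Q_\infty$ on infinite self-avoiding paths such that, for every $k$, the law of
$(\gamma_0,\dots,\gamma_k)$ under $\Q_n$ converges to its law under $\Q_\infty$.
\end{defn}

\begin{thm}\label{t:main}
Assume {\bf (H)}. Put $\beta:=0$ if $d>2\alpha$ and $\beta:=1/4$ if $d=2\alpha$.
\begin{itemize}
\item[(i)] There exists $A_0\in(0,\infty)$ such that
$Z_n\sim A_0\,\mu^n(\log n)^\beta$ as $n\to\infty$.
\item[(ii)] The infinite self-avoiding walk exists.
\item[(iii)] If $\alpha<2$, then under $\Q_n$ the process
$\big((na_n)^{-1/\alpha}\gamma_{\lfloor nv\rfloor}\big)_{0\le v\le1}$ converges in law,
in the Skorokhod $J_1$ topology, to the symmetric $\alpha$-stable process with L\'evy
density $L\mu^{-1}|y|^{-d-\alpha}$.
\end{itemize}
\end{thm}

The constant $L$ may be arbitrarily small, so that $D$ may be very close to the nearest
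neighbor distribution. The theorem says nothing about $d<2\alpha$ or $d=2\alpha\ge4$.
In particular, it does not contain the results of \cite{HHS,He} for $4<d\le2\alpha$.

Our strategy is taken from the potential theory of jump processes, in the form given by
Kim, Song and Vondra\v{c}ek \cite{KSV}, who build on \cite{B} (see also \cite{BKK}). A
jump process which escapes from a boundary point does so, with a definite probability,
by one long jump. As a result, a harmonic function factorizes, up to constants, into a
mean exit time and a term independent of the starting point
\cite[Theorem 2.18]{KSV}. Reduction of oscillation over successive scales then turns
this boundary Harnack principle into the existence of limits of ratios
\cite[Lemma 3.4]{KSV}. For us the set to be avoided is the past of the walk, or another
walk, and a truncated susceptibility replaces the mean exit time. Since there is no
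Markov property, both steps need different proofs. The outcome is a ratio limit theorem
for non-intersection probabilities. One of its instances gives the infinite walk, and
another gives the exponent $1/4$.

We borrow two further ideas. Removing the long edges of a critical model and
differentiating in the cut-off is the method of Hutchcroft \cite{H1,H3}, who obtained
in this way non-perturbative results on long-range percolation at and above its upper
critical dimension. Determining a logarithmic exponent from a first intersection
identity is modeled on Lawler's work \cite{L91,L95} on random walk and loop-erased walk
in four dimensions.

In Section 2 we estimate the truncated susceptibility, prove the boundary Harnack
principle, and deduce that two walks separated by a long jump rarely meet. In Section 3
we sharpen the factorization and prove the ratio limit theorem. In Section 4 we pass to
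walks of fixed length.

A walk is identified with its set of vertices when convenient, and ``SA'' stands for
``self-avoiding''. We write $N(\gamma)$ for the number of vertices of $\gamma$,
$X(\gamma)$ for its endpoint, and $\rad(\gamma):=\max_i|\gamma_i|$. The walk
$\gamma\oplus x\oplus\gamma'$ follows $\gamma$, makes the step $x$, and then follows a
translate of $\gamma'$; it has $N(\gamma)+N(\gamma')$ vertices. For finite sets, $|B|$
is the cardinality and $B-B':=\{y-y':y\in B,\,y'\in B'\}$. The relations $\sim$ and
$\asymp$ mean that the ratio tends to one, respectively stays between two positive
constants. Constants $c,C,c_1,C_1,\dots$ are positive, may depend on $D$, and are
numbered afresh in each proof.

\section{Susceptibility estimates}

Put $J:=D/\mu$. For $0\le t<1/\mu$ define $h(t)$ by $\sum_xJ(x)\wedge h(t)=t$. For
$t>0$ let $S_t:=\{x:J(x)>h(t)\}$ and $V(t):=|S_t|$, and let $\nu_t$ be the uniform
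distribution on $S_t$. Since $h'=1/V$ a.e.,
$$
J_t(x):=(J(x)-h(t))^+=\int_t^{1/\mu}\nu_r(x)\,dr .
$$
Unless stated otherwise, the cut-off parameters $t,s,r$ below lie in $(0,1/2]$. Let
$R(t):=(L/(\mu h(t)))^{1/(d+\alpha)}$. By ({\bf H}), apart from boundedly many points,
$S_t$ lies between the centered lattice balls of radii $R(t)\pm CR(t)^{1-\eps_0}$. As
$t=\int_0^{h(t)}|\{J>h\}|\,dh$, it follows that
\begin{gather}
R(t)\sim c_1t^{-1/\alpha},\qquad V(t)\sim c_2t^{-d/\alpha}\qquad\text{as }t\to0,
\label{e:RV}\\
\sum_x|\nu_t(x+y)-\nu_t(x)|\le C\big(|y|/R(t)+R(t)^{-\eps_0}\big).\label{e:shift}
\end{gather}
In particular $V(t)\ge ct^{-2}$. For $0\le t<s$ let
$\nu_{t,s}:=(s-t)^{-1}\int_t^s\nu_r\,dr$. Then $\nu_{s/2,s}\ge c\nu_s$. If $x$ has law
$\nu_s$ or $\nu_{t,s}$, then for all finite sets $B,B'$,
\begin{equation}\label{e:coll}
\P\big(B\cap(x+B')\ne\emptyset\big)\le\frac{|B-B'|}{V(s)}\le\frac{|B|\,|B'|}{V(s)} .
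\end{equation}

We attach a label in $(0,1/\mu)$ to each step of a walk. Let $W_0$ be the measure on
labeled self-avoiding walks of all lengths which gives the weight
$\prod_i\nu_{r_i}(x_i)\,dr_i$ to the walk with steps $x_i$ and labels $r_i$. Thus
$W_0(N=n+1)=a_n$. Let $W_t$ be the restriction of $W_0$ to the walks all of whose
labels exceed $t$. Forgetting the labels gives the weights $\prod_iJ_t(x_i)$. These
measures are invariant under reversal of the walk and under $\gamma\mapsto-\gamma$.

Since $J_t\le(1-h(t)/\max J)J$, the length has exponential tails under $W_t$. So the
truncated susceptibility $\chi(t):=W_t(1)$ is finite, and it tends to infinity as
$t\to0$. We write $\P_t:=W_t/\chi(t)$, and use the same symbol for the law of several
independent walks with this distribution. Put
$$
T(t):=t\chi(t),\qquad \ell(t):=\E_tN,\qquad
f_t(x):=\P_t\big(\gamma\cap(x+\gamma')=\emptyset\big),\qquad
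f(t):=\sum_x\nu_t(x)f_t(x).
$$

Let $\tau:=\log(1/t)$ and $\partial:=d/d\tau=-t\,d/dt$. Let $(\gamma,x,\gamma')$ have
law $\P_t\otimes\nu_t\otimes\P_t$, and put $\gamma^+:=\gamma\oplus x\oplus\gamma'$. By
reversal, $\P(\gamma^+\SA)=f(t)$. If $F$ is a function of the unlabeled walk, bounded
by a polynomial in $N$ and $\rad$, then $W_t(F)$ is locally Lipschitz in $t$. The
product rule gives $-\frac{d}{dt}W_t(F)=\chi^2\,\E[F(\gamma^+);\gamma^+\SA]$. Hence
\begin{equation}\label{e:flow}
\partial\log\chi=Tf,\qquad \frac1{\chi(t)}=\int_0^tf(r)\,dr,\qquad
\partial\,\E_tF=T\,\E\big[F(\gamma^+)-\E_tF;\ \gamma^+\SA\big].
\end{equation}
Here and below, statements about derivatives hold almost everywhere.

Call an event $A$ concerning walks $\gamma_1,\dots,\gamma_k$ hereditary if it is
preserved when the walks are replaced by initial segments. Cut $\gamma_j$ at $p$
vertices, not necessarily distinct, and drop all constraints between the last $p$
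pieces and the rest. There are at least $N(\gamma_j)^p/p!$ ways to cut, so for
hereditary $A$,
\begin{equation}\label{e:mom}
\E_t[N(\gamma_j)^p\mid A]\le p!\,\chi(t)^p,\qquad p=1,2,\dots
\end{equation}

\begin{lemma}\label{l:short}
There exists $C$ such that $W_t(N\le n)\le C(n+1/t)$ for all $t$ and all $n>0$.
\end{lemma}

\pf Choose $c_1$ such that $V(r)\ge2c_1^2r^{-2}$ for all $r$, and put
$y(r):=rW_r(N\le c_1/r)$. Join two walks counted by $y(r)$ with a step whose label lies
in $(r/2,r]$. By \eqref{e:coll} the result is SA with probability at least $1/2$, and
the joining step can be recognized from its label. Hence $y(r/2)\ge y(r)^2/8$, and so
$y(2^{-j}r)\ge8(y(r)/8)^{2^j}$. Since $a_n=e^{o(n)}$, this forces $y(r)\le8$. Now take
$r=t\wedge(c_1/n)$. \qed

The next proof uses the following observation. If a step $x$ cannot be inserted into a
walk, then the walk has a segment with displacement $-x$, and the two parts outside
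this segment avoid each other.

\begin{prop}\label{p:chi}
There exists $C$ such that $1\le T(t)\le C$ for all $t$.
\end{prop}

\pf The lower bound follows from \eqref{e:flow}. For the upper bound it suffices to
find $C_1,c_1$ such that $T(r)\ge C_1$ implies $f(r)\ge c_1$. Indeed, if
$T(t)\ge2C_1$, then $T\ge C_1$ on $[t/2,t]$, and \eqref{e:flow} gives $T(t)\le2/c_1$.

We will choose first $M\ge1$, and then $C_1$ and $c_1$ depending on $M$. No other
constant in this proof depends on $M$. Suppose that $T(r)\ge C_1$ and $f(r)<c_1$. If
$C_1$ is large, Lemma \ref{l:short} gives $\P_r(N\le c\chi(r))\le1/2$, so
$\ell(r)\ge2c_2\chi(r)$. For an integer $l\in[M/r,2M/r]$, define a measure on $l$-step
walks by
$$
\Pi(F):=\chi(r)^{-2}\int\sum_{i=0}^{N(\gamma)-1-l}
F\big((\gamma_{i+j}-\gamma_i)_{0\le j\le l}\big)\,W_r(d\gamma).
$$
Dropping the constraints on the two outer parts of $\gamma$ shows that $\Pi\le W_r$.
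Also $\Pi(1)\ge(\ell(r)-l)/\chi(r)\ge c_2$, provided $C_1\ge2M/c_2$.

For an $l$-step self-avoiding walk $\eta$, $0\le i\le l$ and $x\in S_r$, let
$\eta^{i,x}:=(\eta_0,\dots,\eta_i,\eta_i+x,\dots,\eta_l+x)$. If $\eta^{i,x}$ is not SA,
then $\eta_k-\eta_j=-x$ for some $j<k$. Cut $\gamma$ at the two corresponding vertices,
and keep the constraint that the two outer parts are disjoint. By symmetry this gives
$$
\Pi(\eta_k-\eta_j=-x)\le W_r(N=k-j+1,\,X=x)\,f_r(x).
$$
Thus $\Pi(\eta^{i,x}\text{ is not SA})\le l\,G(x)f_r(x)$, where
$G(x):=W_r(N\le l+1,\,X=x)$. By Lemma \ref{l:short}, $\sum_xG(x)\le C_2l$, so
$G(x)\le2C_2l/V(r)$ for at least half of the points of $S_r$. Summing over these points
only, we get
$$
\sum_x\nu_r(x)\,\Pi(\eta^{i,x}\SA)\ge\frac{c_2}2-\frac{2C_2l^2}{V(r)}f(r)
\ge\frac{c_2}4,
$$
provided $c_1M^2$ is small enough. Give the inserted step a label in $(r/2,r]$. Then
$(\eta,i,x)$ can be recovered from $\eta^{i,x}$. Since $\Pi\le W_r$ and
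$\nu_{r/2,r}\ge c\nu_r$, we obtain $W_{r/2}(N=l+2)\ge c_3rl\ge c_3M$. Summing over $l$
and using Lemma \ref{l:short},
$$
\frac{c_3M^2}{2r}\le W_{r/2}(N\le2M/r+2)\le\frac{C_3M}r .
$$
This is impossible if $M>2C_3/c_3$. \qed

Let $t\le s$. We denote by $\gamma^s$ the part of $\gamma$ preceding the first step
with label at most $s$. The remainder $o$ is called the tail. It is either empty, or a
pair $(x,\zeta)$ consisting of that step and a walk, and we write
$\gamma=\gamma^s\oplus o$. Put $z:=1/\chi(t)+s-t\le s$, and define a probability
measure on tails by
$$
\Lambda_{t,s}:=z^{-1}\big(\chi(t)^{-1}\delta_\emptyset+(s-t)\,\nu_{t,s}\otimes\P_t\big).
$$
By the definition of $W_t$, with $\theta:=z\chi(s)$,
\begin{equation}\label{e:dec}
\P_t(\gamma^s\in d\xi,\ do)=\theta\,{\bf 1}_{\{\xi\oplus o\SA\}}\,
\P_s(d\xi)\,\Lambda_{t,s}(do),\qquad
1\le\theta\le T(s)\wedge\Big(\inf_{[t,s]}f\Big)^{-1}.
\end{equation}
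The last bound holds because $1/\chi(s)=1/\chi(t)+\int_t^sf$.

We can now prove the boundary Harnack principle. Its constants do not depend on the
shape of the set $B$.

\begin{thm}\label{t:bhp}
There exists $c>0$ with the following property. Let $t\le s$ and
$B\subset\Z^d\setminus\{0\}$ with $|B|\le1/s$. Then the measure
$\P_t(\gamma^s\in d\xi,\ \gamma\cap B=\emptyset)$ has a density $\rho$ with respect to
$W_s$, and
$$
\frac{cs}{1+sN(\xi)}\le\rho(\xi)\le s\qquad\text{whenever }\xi\cap B=\emptyset .
$$
In particular, $\P_t(\gamma\cap B=\emptyset)\asymp s\,W_s(\gamma\cap B=\emptyset)$.
\end{thm}

\pf Put $G_t(y):=W_t(X=y)$. Cutting a walk at $y$ gives $\P_t(y\in\gamma)\le G_t(y)$.
Since $-\frac d{dt}G_t(y)\le\chi(t)^2/V(t)\le C$, we have $G_t\le G_r+Cr$ for $t<r$.
Hence, if $(x,\zeta)$ has law $\nu_{t,r}\otimes\P_t$,
\begin{equation}\label{e:point}
\P(y\in x+\zeta)\le\chi(r)/V(r)+Cr\le C_1r,\qquad y\in\Z^d .
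\end{equation}
By \eqref{e:dec}, for $\xi\cap B=\emptyset$,
$$
\rho(\xi)=\frac1{\chi(t)}+\int_t^s(\nu_r\otimes\P_t)
\big((X(\xi)+x+\zeta)\cap(\xi\cup B)=\emptyset\big)\,dr\le s .
$$
We may assume $C_1\ge1$. Let $r_0:=s/(2C_1(1+sN(\xi)))$. If $t\ge r_0/2$, then
$\rho(\xi)\ge1/\chi(t)\ge cr_0$ by Proposition \ref{p:chi}. Otherwise we integrate over
$(t,r_0)$ only. As $C_1r_0|\xi\cup B|\le1/2$, \eqref{e:point} gives
$\rho(\xi)\ge(r_0-t)/2\ge r_0/4$. The last assertion follows from Jensen's inequality,
\eqref{e:mom} and Proposition \ref{p:chi}. \qed

\begin{lemma}\label{l:rad}
Suppose that $\alpha<2$ and $f(t)\to1$ as $t\to0$. Then $\E_t\,\rad^2\le CR(t)^2$.
\end{lemma}

\pf In this proof we may use the Euclidean norm. By \eqref{e:flow}, $T\to1$. Fix
$\delta>0$ with $1+2\delta<2/\alpha$. Since $X(\gamma)$, $x$ and $X(\gamma')$ are
independent and symmetric, \eqref{e:flow} gives, for small $t$,
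$$
\partial\,\E_t|X|^2\le T\big((2-f)\E_t|X|^2+CR^2\big)\le(1+\delta)\E_t|X|^2+CR^2 .
$$
As $R^2\asymp e^{2\tau/\alpha}$, Gronwall's inequality yields $\E_t|X|^2\le CR^2$. Next,
$$
\rad(\gamma^+)^2\le\rad(\gamma)^2+(1+\delta)\rad(\gamma')^2+C(|X(\gamma)|^2+|x|^2).
$$
Thus $\partial\,\E_t\rad^2\le(1+2\delta)\E_t\rad^2+CR^2$ for small $t$, and we conclude
in the same way. \qed

The two quantities which govern the rest of the paper are
$$
q(t):=\P_t(\gamma\cap\gamma'=\{0\})=\frac{\ell(t)}{\chi(t)},\qquad
g(t):=\frac{\E_t|\gamma-\gamma'|}{V(t)} .
$$
The identity for $q$ holds because two walks meeting only at the origin form a single
walk with a marked vertex. By \eqref{e:RV}, \eqref{e:coll} and Proposition \ref{p:chi},
\begin{equation}\label{e:g}
1-f(t)\le g(t)\le\frac{\ell(t)^2}{V(t)}\le Cq(t)^2\,t^{d/\alpha-2}.
\end{equation}
The following result takes the place of a small parameter.

\begin{prop}\label{p:g}
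As $t\to0$, we have $g(t)\to0$, and consequently $f(t)\to1$ and $T(t)\to1$.
\end{prop}

\pf Theorem \ref{t:bhp} with $B=\emptyset$ gives $q(t)\le Cq(s)$ for $t\le s$. So
either $q(t)\to0$ or $\inf q>0$. In view of \eqref{e:g}, we may assume that $d=2\alpha$
and $\inf q>0$.

{\it Step 1.} We show that
\begin{equation}\label{e:noshort}
\lim_{\delta\to0}\limsup_{t\to0}\P_t(N\le\delta/t)=0 .
\end{equation}
Since $\ell(s)\ge c/s$ and $\E_sN^2\le C/s^2$, there is $c_1$ such that
$\P_s(c_1<sN\le1/c_1)\ge c_1$ for all $s$. Let $K>1/c_1$ be large, $s:=Kt$ and
$n:=1/(Ks)$. Form $\gamma\oplus x\oplus\eta\oplus x'\oplus\gamma'$, where $\gamma$ and
$\gamma'$ have labels above $t$ and at most $n$ vertices, $\eta$ has labels above $s$
and satisfies $c_1<sN(\eta)\le1/c_1$, and $x,x'$ have labels in $(t,s]$. By
\eqref{e:coll} this walk is SA with probability at least $1-C/K\ge1/2$. The
decomposition is unique, since $\eta$ is the only maximal segment with labels above $s$
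that has more than $n$ vertices. Therefore
$$
\chi(t)\ge\tfrac12W_t(N\le n)^2(s-t)^2c_1\chi(s).
$$
This gives $\P_t(N\le K^{-2}/t)^2\le C/K$, and \eqref{e:noshort} follows.

{\it Step 2.} We show that $f(t)\to1$. Suppose instead that $1-f(t_j)\ge4\eps>0$ along
a sequence $t_j\to0$. Let $t=t_j$ and $s=Kt$. Let $(\gamma,x,\gamma')$ have law
$\P_t\otimes\nu_t\otimes\P_t$, and put $\xi:=(\gamma')^s$. By Theorem \ref{t:bhp} the
law of $\xi$ is at most $C\P_s$. In particular $\gamma$ meets $x+\xi$ with probability
at most $C\ell(t)\ell(s)/V(t)\le C/K$. Using also \eqref{e:noshort} and \eqref{e:mom},
we can fix $K$, $\delta$ and $M$ so that, for all large $j$, the event
\begin{equation}\label{e:event}
\gamma\cap(x+\gamma')\ne\emptyset,\quad \gamma\cap(x+\xi)=\emptyset,\quad
N(\xi)\ge\delta/s,\quad N(\gamma)+N(\gamma')\le M/t
\end{equation}
has probability at least $\eps$.

On this event give $x$ a label in $(t/2,t]$, and choose a vertex of $x+\xi$ as a new
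origin. Let $\gamma_1$ run from this vertex backwards along $x+\xi$, make the step
$-x$, and then follow $\gamma$. Let $\gamma_2$ run from it forwards along $x+\gamma'$.
Both walks are SA, and the pair belongs to
$$
E_t:=\big\{\gamma_1^{Kt}\cap\gamma_2^{Kt}=\{0\},\ \gamma_1\cap\gamma_2\ne\{0\},\
N(\gamma_1)\vee N(\gamma_2)\le M/t\big\}.
$$
The construction preserves weights. It is injective, because only one step has a label
at most $t$. There are at least $\delta/s$ choices of the vertex, so
$$
(W_{t/2}\otimes W_{t/2})(E_t)\ge c\,t\,\chi(t)^2\,\eps\,\delta/s\ge c_2t^{-2}.
$$
Apply the lower bound of Theorem \ref{t:bhp} to each of two independent walks. We get
$$
\P_{t'}\big((\gamma_1^{t_j/2},\gamma_2^{t_j/2})\in E_{t_j}\big)\ge c_3
\qquad\text{for all }t'\le t_j/2,
$$
where $c_3$ does not depend on $j$ or $t'$. Passing to a subsequence, we may assume
that $Kt_{j+1}\le t_j/2$. Then these events are disjoint: the $j$-th one says that
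certain initial segments meet away from the origin, while the later ones say that
longer initial segments do not. Letting $t'\to0$ gives a contradiction.

{\it Step 3.} We have $V(t)g(t)=\sum_x(1-f_t(x))$. Fix $K\ge1$. Since
$\P_t\le CK\,\P_{t/K}$, the sum over $x\in S_{t/K}$ is at most
$CK^2V(t/K)(1-f(t/K))$, which is $o(V(t))$ by Step 2. The rest of the sum is at most
$$
C+\E_t\big[N(\gamma)N(\gamma');\ \rad(\gamma)+\rad(\gamma')\ge R(t/K)/2\big]
\le C+Ct^{-2}K^{-1/\alpha},
$$
by the Cauchy--Schwarz inequality, \eqref{e:mom} and Lemma \ref{l:rad}. Hence
$\limsup_{t\to0}g(t)\le CK^{-1/\alpha}$ for every $K$. \qed

\section{Ratio limits}

Let $H$ be a simple graph on $\{1,\dots,k\}$ with $|H|$ edges, and let $B$ be a finite
subset of $\Z^d\setminus\{0\}$. In this section we study the hereditary events
$$
A=A(H,B):=\big\{\gamma_i\cap\gamma_j=\{0\}\text{ for all }ij\in H,\ \
\gamma_1\cap B=\emptyset\big\}
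$$
and their probabilities $p_A(t):=\P_t(A)>0$. Constants may now depend on $A$, and $t$
is always assumed to be small enough.

Let $(x,\gamma')$ have law $\nu_t\otimes\P_t$ and be independent of
$\gamma_1,\dots,\gamma_k$. Put $\omega_i:=X(\gamma_i)+x+\gamma'$. Let $\Gamma_i$ be the
union of $\gamma_i$, of the walks $\gamma_j$ with $ij\in H$ and, if $i=1$, of $B$.
Differentiating in each walk as in \eqref{e:flow}, and using that $A$ is hereditary, we
find
\begin{equation}\label{e:pA}
\partial\log p_A=T\sum_{i=1}^k\Big(1-f-\P_t(\omega_i\cap\Gamma_i\ne\emptyset\mid A)\Big).
\end{equation}
For a fixed walk $\gamma$ put $\Phi_t(\gamma):=\E_t|\gamma-\gamma'|/V(t)$, where only
$\gamma'$ is averaged. By \eqref{e:coll}, given $\gamma_1,\dots,\gamma_k$, the set
$\omega_i$ meets $\gamma_j$ with probability at most $\Phi_t(\gamma_j)$. The function
$\Phi_t$ is subadditive under concatenation, $\E_t\Phi_t=g(t)$, and
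$\Phi_t\le Ct^{d/\alpha-1}N$. With
$m_A(t):=\max_j\E_t[\Phi_t(\gamma_j)\mid A]$, it follows that
\begin{equation}\label{e:pAb}
|\partial\log p_A|\le C\big(g+m_A+t^{d/\alpha-1}\big)\le Ct^{d/\alpha-2},
\end{equation}
where the second bound uses \eqref{e:mom}. This will suffice when $d>2\alpha$. From here
until Theorem \ref{t:ratio} we assume that $d=2\alpha$, and we write $g$ for $g(t)$.

Let $A_*:=A(H_*,\emptyset)$, where $H_*$ has the four edges $12$, $34$, $13$, $14$, and
put $u:=p_{A_*}$. Given $y\in\gamma-\gamma'$, cut $\gamma$ and $y+\gamma'$ at the first
vertex of $\gamma$ which lies on $y+\gamma'$, and move this vertex to the origin. Let
$\gamma_1,\gamma_2$ be the backward and forward parts of $\gamma$, and
$\gamma_3,\gamma_4$ those of $y+\gamma'$. This is a weight preserving bijection from the
triples $(\gamma,\gamma',y)$ onto $A_*$. So for every $\psi\ge0$,
\begin{equation}\label{e:first}
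\E_t\sum_{y\in\gamma-\gamma'}\psi(y)
=\chi(t)^2\,\E_t\big[\psi(X(\gamma_3)-X(\gamma_1));A_*\big].
\end{equation}
Taking $\psi=1$ and using \eqref{e:RV} and Proposition \ref{p:g}, we get
$\lambda\in(0,\infty)$ such that
\begin{equation}\label{e:gu}
g(t)=\chi(t)^2u(t)/V(t)\sim\lambda u(t).
\end{equation}

\begin{lemma}\label{l:slow}
We have $|\partial\log p_A|\le Cg^{1/2}$. Moreover, $g\ge c\tau^{-2}$, and
$g(r)\asymp g$ for $t\le r\le tg^{-4}$.
\end{lemma}

\pf Let $K:=c_1g^{-1/2}$ and $s:=Kt$, with $c_1$ small. Since $g\ge1/V(t)$, we have
$s\le1/2$, and $K\to\infty$ by Proposition \ref{p:g}. By \eqref{e:dec}, subadditivity
and \eqref{e:mom},
$$
\E_t[\Phi_t(\gamma_j);A]\le Cp_A(s)\big(\E_s[\Phi_t(\gamma_j)\mid A]+g\big)
\le Cp_A(s)(K^{-1}+g).
$$
To bound $p_A(t)$ from below, we repeat the proof of Theorem \ref{t:bhp} with $k$
walks. Take $(\xi_i)$ with law $\P_s(\,\cdot\mid A)$, and attach independent tails with
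law $\Lambda_{t,s}$. With probability at least $(\eps/2)^k$, every tail begins with a
label in $(t,\eps s]$. Condition on this. By \eqref{e:point} and \eqref{e:mom}, some tail
meets $B\cup\bigcup_i\xi_i$ with probability at most $C\eps$. By \eqref{e:coll}, some
two tails meet with probability at most $CgV(t)/V(s)\le Cc_1^2$. For small $\eps$ and
$c_1$, \eqref{e:dec} therefore gives $p_A(t)\ge cp_A(s)$.

Thus $m_A\le Cg^{1/2}$, and the first assertion follows from \eqref{e:pAb}. For $A=A_*$,
together with \eqref{e:gu}, it says that $u^{-1/2}$ is a Lipschitz function of $\tau$.
This implies the other two assertions. \qed

We can now replace the constants in the factorization by $1+o(1)$.

\begin{lemma}\label{l:fact}
Let $2\le K\le g^{-4}$ and $s:=Kt$. Let $(\xi_i)_{i\le k}$ have law
$\P_s(\,\cdot\mid A)$, and let $o_1,\dots,o_k$ have law $\Lambda_{t,s}$ and be
independent of each other and of $(\xi_i)$. Then $\P_t(\,\cdot\mid A)$ is the law of
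$(\xi_i\oplus o_i)_{i\le k}$ conditioned on an event of probability at least
$1-Cg\log K$. Furthermore,
\begin{equation}\label{e:mA}
m_A(t)\le Cg,\qquad \E_t\big[|X(\gamma_j)|\bigm| A\big]\le CR(t).
\end{equation}
\end{lemma}

\pf The event is that the walks $\xi_i\oplus o_i$ are SA and satisfy $A$. By
\eqref{e:dec} its probability equals $p_A(t)/(\theta^kp_A(s))$. By \eqref{e:g} and
Lemma \ref{l:slow} we have $\theta\le1+Cg$, and the probability is at least
$1-Cg^{1/2}\log K\ge1/2$. Taking $K=1/g$, we get $m_A(t)\le2(C/K+g)\le Cg$. Now
\eqref{e:pAb} improves to $|\partial\log p_A|\le Cg$, which gives the stated bound on
the probability.

Let $y(t):=\E_t[|X(\gamma_j)|\mid A]/R(t)$. For a large fixed $K$, the first part and
Lemma \ref{l:rad} give
$$
y(t)\le2\,\frac{R(Kt)}{R(t)}\,y(Kt)+C\le\tfrac12y(Kt)+C .
$$
As $y$ is locally bounded on $(0,1/2]$, it is bounded. \qed

\begin{lemma}\label{l:Phi}
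For $t\le r\le tg^{-4}$ we have $\Phi_t\le C(t/r)\Phi_r$. Moreover,
$\E_t\Phi_t^2\le Cg^2$.
\end{lemma}

\pf Let $F\ge0$ be subadditive under concatenation. By \eqref{e:flow}, with
$\partial$ now acting on $r$,
$$
\partial\,\frac{\E_rF}{\chi(r)}\le2T(1-f)\frac{\E_rF}{\chi(r)},\qquad
\partial\,\frac{\E_rF^2}{\chi(r)}\le2T(1-f)\frac{\E_rF^2}{\chi(r)}
+2T\frac{(\E_rF)^2}{\chi(r)} .
$$
By Lemma \ref{l:slow}, the integral of $(1-f(r))\,dr/r$ over $[t,tg^{-4}]$ is bounded.
So the first inequality gives $\E_tF\le C(r/t)\E_rF$. We apply this to
$F=|\gamma-\,\cdot\,|$ with $\gamma$ fixed. Since $V(r)/V(t)\le C(t/r)^2$, the first
assertion follows, and in particular $\E_r\Phi_t\le Cgt/r$. The second inequality, with
$F=\Phi_t$ and $s=tg^{-2}$, now gives
$$
\E_t\Phi_t^2\le C\,\frac st\,\E_s\Phi_t^2
+C\int_t^s\frac rt\Big(\frac{gt}r\Big)^2\frac{dr}r\le C\,\frac ts+Cg^2\le Cg^2 .
$$
Here we used $\Phi_t\le CtN$ and \eqref{e:mom}. \qed

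By \eqref{e:mA}, the probabilities in \eqref{e:pA} are of order at most $g$. The next
lemma is the oscillation reduction step. It shows that conditioning on $A$ changes them
only by $O(g^{4/3})$. Put
$$
\kappa(t):=\P_t(\omega_1\cap\gamma_2\ne\emptyset).
$$

\begin{lemma}\label{l:osc}
For $A=A(H,B)$ we have $\partial\log p_A=-2|H|\,T\kappa+O(g^{4/3})$.
\end{lemma}

\pf We first show that, for all $i$ and $j$, possibly equal,
\begin{equation}\label{e:one}
\big|\P_t(\omega_i\cap\gamma_j\ne\emptyset\mid A)
-\P_t(\omega_i\cap\gamma_j\ne\emptyset)\big|\le Cg^{4/3}.
\end{equation}
Use Lemma \ref{l:fact} with $K=g^{-4}$. For a nonempty tail write $o_j=(x_j,\zeta_j)$
and $X(o_j):=x_j+X(\zeta_j)$, and put $X(\emptyset):=0$. Let $F$ be the conditional
probability, given all $\xi_l$ and $o_l$, that $\omega_i$ meets $\xi_j\oplus o_j$. Let
$F^\circ$ be the conditional probability that $X(o_i)+x+\gamma'$ meets $x_j+\zeta_j$,
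with $F^\circ:=0$ if $o_j$ is empty. Then $F^\circ$ depends only on the tails. By
\eqref{e:shift},
$$
|F-F^\circ|\le\Phi_t(\xi_j)+C\,\frac{|X(\xi_i)-X(\xi_j)|}{R(t)}+CR(t)^{-\eps_0}.
$$
By \eqref{e:mom} and \eqref{e:mA}, the right side has mean at most
$C(K^{-1}+K^{-1/\alpha}+t^{\eps_0/\alpha})\le Cg^2$. Since
$F^\circ\le\Phi_t(\zeta_j)$, Lemma \ref{l:Phi} gives $\E(F^\circ)^2\le Cg^2$. By the
Cauchy--Schwarz inequality, conditioning on the event in Lemma \ref{l:fact} changes the
mean of $F^\circ$ by at most $Cg(g\log K)^{1/2}$. Hence
$$
\P_t(\omega_i\cap\gamma_j\ne\emptyset\mid A)
=\int F^\circ\,d\Lambda_{t,s}^{\otimes k}+O(g^{4/3}).
$$
The integral does not depend on $A$. Comparing with the case in which $H$ has no edges
and $B=\emptyset$ proves \eqref{e:one}.

Next we show that, for $j\ne j'$,
\begin{equation}\label{e:two}
\P_t(\omega_i\text{ meets both }\gamma_j\text{ and }\gamma_{j'}\mid A)\le Cg^{4/3}.
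\end{equation}
We may assume that $j'\ne i$. Use Lemma \ref{l:fact} with $K=g^{-1/3}$, and remove the
conditioning in that lemma at the cost of a factor $2$. By Lemma \ref{l:Phi} and
\eqref{e:mA}, $\omega_i$ meets $\xi_j\cup\xi_{j'}$ with probability at most
$Cm_A(s)/K\le Cg/K$. Given all variables except $o_{j'}$, the tail of the $j'$-th walk
meets $\omega_i$ with probability at most $\Phi_t(\gamma')V(t)/V(s)$, by
\eqref{e:coll}. Given $\gamma'$, the tail of the $j$-th walk meets $\omega_i$ with
probability at most $\Phi_t(\gamma')$, as one sees by averaging first over $x$. So both
tails meet $\omega_i$ with probability at most $CK^2\E_t\Phi_t^2\le CK^2g^2$. This
proves \eqref{e:two}.

Finally, $\omega_1$ meets $B$ with probability at most $Ct\le Cg^2$. Also
$\P_t(\omega_i\cap\gamma_j\ne\emptyset)$ equals $1-f$ if $j=i$, and $\kappa$ otherwise.
By inclusion--exclusion, \eqref{e:one} and \eqref{e:two},
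$$
\P_t(\omega_i\cap\Gamma_i\ne\emptyset\mid A)=1-f+\deg_H(i)\,\kappa+O(g^{4/3}).
$$
Substituting this in \eqref{e:pA} proves the lemma. \qed

\begin{lemma}\label{l:kappa}
The ratio $\kappa(t)/g(t)$ converges to some $\kappa_0>0$ as $t\to0$.
\end{lemma}

\pf We first find the limit law of $X/R(t)$ under $\P_t$. Fix $K>1$ and let $s=Kt$.
Cutting at every step with label at most $s$ shows that $W_t$ is a restriction of
$$
\sum_{j\ge0}(s-t)^j\,W_s\otimes(\nu_{t,s}\otimes W_s)^{\otimes j}.
$$
Since $T\to1$, this measure has total mass $\chi(s)/(1-(s-t)\chi(s))\sim\chi(t)$. So the
restriction removes a vanishing fraction of the mass. For $w\in\R^d$ put
$b_1:=\E_s\cos(w\cdot X/R(t))$ and $b_2:=\sum_x\nu_{t,s}(x)\cos(w\cdot x/R(t))$. Summing
the geometric series, we get
$$
\E_t\,e^{iw\cdot X/R(t)}=\frac{b_1}{K-(K-1)b_1b_2}+o(1).
$$
By Lemma \ref{l:rad}, $K(1-b_1)\le C|w|^2K^{1-2/\alpha}$. By \eqref{e:RV}, with $U$
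uniform on the unit ball,
$$
(K-1)(1-b_2)\to\Psi_K(w):=\int_1^K\big(1-\E\cos(v^{-1/\alpha}w\cdot U)\big)\,dv .
$$
Letting $t\to0$ and then $K\to\infty$, we see that the characteristic function of
$X/R(t)$ tends to $1/(1+\Psi_\infty)$. This corresponds to the position $Y$, at an
independent exponential time, of the L\'evy process with exponent $\Psi_\infty$. Its
L\'evy measure is infinite and absolutely continuous, which implies that $Y$ has a
density \cite[Theorem 27.7]{Sa}. Since the exponential time can be small, the law of
$Y$ charges every neighborhood of the origin.

Let $X_0$ be the endpoint of an independent walk with law $\P_t$. By \eqref{e:first},
$$
\kappa/g=\P_t\big(X(\gamma_3)-X(\gamma_1)-X_0\in S_t\bigm|A_*\big).
$$
By Lemma \ref{l:fact} with $K=1/g$, the pair $(X(\gamma_1),X(\gamma_3))/R(t)$ has the
same limit law as $(X(o_1),X(o_3))/R(t)$, with or without conditioning on $A_*$.
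Therefore $\kappa/g\to\P(|Y_1+Y_2+Y_3|<1)>0$, where the $Y_i$ are independent copies of
$Y$. \qed

We come to the main result of this section. It covers both cases of ({\bf H}).

\begin{thm}\label{t:ratio}
For every $A=A(H,B)$, the ratio $p_A(t)/q(t)^{|H|}$ converges to a limit in
$(0,\infty)$ as $t\to0$. Furthermore, $\partial\log q\to0$, and there exists
$A_0\in(0,\infty)$ such that $q(t)\sim A_0^{-1}\tau^{-\beta}$.
\end{thm}

\pf Note that $q=p_A$ when $H$ is a single edge and $B=\emptyset$. If $d>2\alpha$, the
right side of \eqref{e:pAb} tends to zero and is integrable in $\tau$, and all the
assertions follow.

Let $d=2\alpha$. By Lemma \ref{l:osc}, Lemma \ref{l:kappa} and \eqref{e:gu},
$$
\partial(1/u)=\frac{8T\kappa+O(g^{4/3})}{u}\to8\kappa_0\lambda .
$$
Hence $u\sim(8\kappa_0\lambda\tau)^{-1}$, and $g^{4/3}$ is integrable in $\tau$. Lemma
\ref{l:osc} gives $\partial\log q\to0$ and $\partial\log(p_A/q^{|H|})=O(g^{4/3})$, so
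the ratio converges. Since $H_*$ has four edges, $u/q^4$ has a positive finite limit.
Thus $q$ is asymptotic to a multiple of $\tau^{-1/4}$. \qed

\section{Walks of fixed length}

By Theorem \ref{t:ratio}, \eqref{e:g} and \eqref{e:flow}, in both cases of ({\bf H}),
\begin{equation}\label{e:sum}
\ell(t)\sim\frac1{A_0t\tau^\beta},\qquad \partial\log\ell\to1,\qquad
1-f\le\frac{\ell^2}{V}\le C\tau^{-1/2},\qquad 1\le T\le1+C\tau^{-1/2}.
\end{equation}
We will cut an $n$-step walk into almost independent pieces and apply a renewal
theorem. For this we need estimates on $\pi_t(m):=\P_t(N=m)$ and
$\varphi_t(w):=\E_te^{iwN}$.

\begin{lemma}\label{l:length}
The following hold for small $t$.
\begin{itemize}
\item[(a)] $\E_tN^p\le C_p\ell^p$ for every integer $p\ge1$, and $\E_tN^2\sim2\ell^2$.
\item[(b)] $|\varphi_t(w)|\le1-c\,(1\wedge w^2\ell^2)$ for $|w|\le\pi$.
\item[(c)] $\sup_m\pi_t(m)\le C\tau^{1/2}/\ell$, and
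$\pi_t(m)\le C\tau^{1/4}\ell^{-1}(\ell/m)^6$ for all $m\ge1$.
\end{itemize}
\end{lemma}

\pf (a) Let $M_p:=\E_tN^p/\ell^p$, so that $M_1=1$. By \eqref{e:flow} and
\eqref{e:sum}, for $p\ge2$,
$$
\partial M_p\le-(p-1-o(1))M_p+T\sum_{0<j<p}\binom pjM_jM_{p-j}.
$$
By induction every $M_p$ is bounded. The Cauchy--Schwarz inequality then gives
$\E[N(\gamma^+)^2;\gamma^+\text{ is not SA}]=o(\ell^2)$. So
$\partial M_2=2-M_2+o(1)$, and $M_2\to2$.

(b) By (a) and Taylor's formula, there are $c_0,c_1\in(0,1/2)$ such that
$|\varphi_t(w)|\le1-c_1w^2\ell^2$ when $|w|\ell\le c_0$. By \eqref{e:flow},
$$
\partial|\varphi_t|\le-T|\varphi_t|(1-|\varphi_t|)+2T(1-f).
$$
Thus there is $t_0$ such that, for $t\le t_0$, the inequality
$|\varphi_t(w)|\le1-c_1c_0^2$ is preserved as $t$ decreases. If
$|w|\ell(t_0)\le c_0<|w|\ell(t)$, then $|w|\ell(r)=c_0$ for some $r\in(t,t_0]$, so this
inequality holds at $t$. It remains to consider $|w|>c_0/\ell(t_0)$. Removing the last
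step of a walk gives $\pi_t(m)\ge\mu\,\pi_t(m+1)$. Grouping consecutive values of $m$,
we get, for every real $b$,
$$
\sum_m\pi_t(m)\big(1-\cos(wm-b)\big)\ge\mu\,\P_t(N\ge2)\big(1-\cos(w/2)\big)\ge c .
$$
For a suitable $b$ the left side equals $1-|\varphi_t(w)|$.

(c) We average the submultiplicative inequality, in the spirit of \cite{H19}. For
$t\ge0$ and $1\le i\le m$,
$$
2\,W_t(N=m)^{1/2}\le W_t(N=i)+W_t(N=m+1-i).
$$
Averaging over $(m+1)/3\le i\le2(m+1)/3$ gives
\begin{equation}\label{e:avg}
W_t(N=m)\le Cm^{-2}\,W_t(m/3\le N\le m)^2 .
\end{equation}
By (a), $\pi_t(m)\le C\chi m^{-2}(\ell/m)^4$. As $\chi\le C\tau^{1/4}\ell$, this proves
the second bound, and the first one for $m\ge\ell$.

By (a) we also have $\E_re^{-N/\ell(r)}\le1-c$ for small $r$. For large $m$ choose $r$
with $\ell(r)=m$, and cut at all labels at most $r$. Since $T(r)\to1$,
$$
W_0(N\le m)\le e\sum_{j\ge1}r^{j-1}W_r(e^{-N/m})^j\le C/r\le Cm(\log m)^{1/4}.
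$$
Now \eqref{e:avg} gives $W_0(N=m)\le C(\log(m+1))^{1/2}$. Since
$\pi_t(m)\le W_0(N=m)/\chi$ and $\chi\ge\ell$, the first bound also holds for
$m\le\ell$. \qed

For large $n$ put $K:=(\log n)^{1/5}$, and choose $s=s_n$ such that $K\ell(s)=n+1$. Then
$\log(1/s)\sim\log n$. In the rest of the paper $\ell$, $T$, $\tau$ and $\varphi$ are
evaluated at $s$. Define
$$
U(m):=\sum_{j\ge1}T^j\,\pi_s^{*j}(m).
$$

\begin{lemma}\label{l:renewal}
For every $\delta\in(0,1)$, $\ell\,U(m)\to1$ as $n\to\infty$, uniformly in
$\delta n\le m\le n+1$.
\end{lemma}

\pf Let $j_1:=\lceil\sqrt K\rceil$ and $j_2:=\lceil C_1K\rceil$, with $C_1$ large. If
$j$ numbers sum to $m$, one of them is at least $m/j$. So by Lemma \ref{l:length}(c),
$$
\ell\sum_{j<j_1}\pi_s^{*j}(m)\le C\tau^{1/4}\sum_{j<j_1}j\Big(\frac j{\delta K}\Big)^6
\le C\delta^{-6}\tau^{1/4}K^{-2}\to0 .
$$
Since $\E_se^{-N/\ell}\le1-c$, we have
$\pi_s^{*j}(m)\le e^K(1-c)^{j-1}\sup\pi_s$. Hence
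$\ell\sum_{j\ge j_2}T^j\pi_s^{*j}(m)\to0$ if $C_1$ is large. By \eqref{e:sum},
$T^{j_2}\to1$.

Let $\tilde\pi$ be the geometric distribution on $\{1,2,\dots\}$ with mean $\ell$, and
let $\tilde\varphi$ be its characteristic function. It satisfies all the estimates of
Lemma \ref{l:length}, and hence the two bounds above. Moreover,
$\sum_{j\ge1}\tilde\pi^{*j}(m)=1/\ell$. So it remains to show that
$$
\sum_{j_1\le j<j_2}\big(\pi_s^{*j}(m)-\tilde\pi^{*j}(m)\big)
=\frac1{2\pi}\int_{-\pi}^\pi(F_{j_1}-F_{j_2})e^{-imw}\,dw=o(1/\ell),
\qquad F_j:=\frac{\varphi^j}{1-\varphi}-\frac{\tilde\varphi^j}{1-\tilde\varphi}.
$$
Let $j\ge j_1$ and $y:=|w|\ell$, and let $c_0$ be small. By Lemma \ref{l:length}(b),(c)
and Parseval's identity, the integral of $|F_j|$ over $\{y>c_0\}$ is at most
$Ce^{-cj}\tau^{1/2}/\ell=o(1/\ell)$. For $y\le c_0$, Lemma \ref{l:length}(a) gives
$$
|1-\varphi|\wedge|1-\tilde\varphi|\ge y/2,\qquad
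|\varphi-\tilde\varphi|\le(\eps_n+Cy)y^2,
$$
with $\eps_n\to0$. Thus $|F_j|\le C(\eps_n+y)(1+jy)e^{-cjy^2}$. The integral of this in
$w$ is at most $C(\eps_n+j^{-1/2})/\ell=o(1/\ell)$. \qed

\noindent{\bf Proof of Theorem \ref{t:main}.}
(i) Cut an $n$-step labeled walk at all steps with label at most $s$, and write it as
$\xi_1\oplus x_1\oplus\dots\oplus x_{j-1}\oplus\xi_j$. Then $W_0$ on $n$-step walks is
the restriction to SA concatenations of the measure
\begin{equation}\label{e:free}
\frac1s\sum_{j\ge1}T^j\,{\bf 1}_{\{N(\xi_1)+\dots+N(\xi_j)=n+1\}}\,
\P_s^{\otimes j}\otimes\nu_{0,s}^{\otimes(j-1)} .
\end{equation}
Given the pieces, two vertices in different pieces coincide with probability at most
$1/V(s)$. So the concatenation fails to be SA with probability at most
$$
(n+1)^2/V(s)=K^2\ell^2/V(s)\le C(\log n)^{-1/10}.
$$
By Lemma \ref{l:renewal} and \eqref{e:sum},
\begin{equation}\label{e:an}
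a_n\sim\frac{U(n+1)}s\sim\frac1{s\ell}\sim A_0(\log n)^\beta .
\end{equation}

(ii) The same argument shows that $\Q_n$ is within total variation distance $o(1)$ of
the normalization of \eqref{e:free}. Let $(\xi_i,x_i)_{i\ge1}$ now be independent with
law $\P_s\otimes\nu_{0,s}$. Put
$\hat\gamma:=\xi_1\oplus x_1\oplus\xi_2\oplus\cdots$ and
$\sigma_j:=N(\xi_1)+\dots+N(\xi_j)$. By Lemma \ref{l:length}(a),
\begin{equation}\label{e:lln}
\sigma_{\lfloor Kv\rfloor}/n\to v\quad\text{in probability, uniformly for }v\in[0,2].
\end{equation}
Fix $\delta\in(0,1/8]$ and let $j:=\lfloor(1-\delta)K\rfloor$. Consider the first $j$
pieces and joining steps under the normalization of \eqref{e:free}, on the event that
there are more than $j$ pieces. Their density with respect to the independent law is
$T^jU(n+1-\sigma_j)/U(n+1)$. By \eqref{e:lln} and Lemma \ref{l:renewal}, it tends to one
in probability. Consequently
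\begin{equation}\label{e:tv}
\begin{array}{c}
\text{the first $\lfloor(1-2\delta)n\rfloor$ steps under $\Q_n$, and those of
$\hat\gamma$,}\\
\text{have laws at total variation distance $o(1)$.}
\end{array}
\end{equation}

Let $\eta$ be a $k$-step self-avoiding walk and $B:=(\eta-\eta_k)\setminus\{0\}$. Since
$\P_s(N\le k)\to0$, \eqref{e:tv} gives
$$
\Q_n(\gamma\text{ begins with }\eta)+o(1)=\P_s(\gamma\text{ begins with }\eta)
=\P_s(\gamma\cap B=\emptyset)\prod_{i=1}^kJ_s(\eta_i-\eta_{i-1}).
$$
The right side converges, by Theorem \ref{t:ratio} applied to a graph with one vertex.
It is bounded by $\prod_iJ(\eta_i-\eta_{i-1})$, which is summable over $\eta$. So for
each $k$ the limits form a probability distribution, and these distributions are
consistent. Kolmogorov's extension theorem gives $\Q_\infty$.

(iii) Put $r_n:=(na_n)^{1/\alpha}$. By \eqref{e:an}, $r_n^\alpha\sim K/s$, so
$r_n\asymp K^{1/\alpha}R(s)$. The function $s\nu_{0,s}=J\wedge h(s)$ is at most
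$C|x|^{-d-\alpha}$, and equals $J$ outside a ball of radius $o(r_n)$. By ({\bf H}) and
convergence of Riemann sums,
$$
K\sum_x\nu_{0,s}(x)\big(1-\cos(w\cdot x/r_n)\big)\to
\frac L\mu\int_{\R^d}\frac{1-\cos(w\cdot y)}{|y|^{d+\alpha}}\,dy,\qquad w\in\R^d .
$$
For a triangular array of random walks, convergence at time one to the law of a L\'evy
process implies convergence of the processes in $J_1$ \cite[Theorem 16.14]{Ka}. Hence
$r_n^{-1}\sum_{i\le Kv}x_i$ converges to the stable process in the statement.

The variables $X(\xi_i)$ are independent and symmetric. By Doob's inequality and Lemma
\ref{l:rad},
$$
r_n^{-2}\,\E\Big[\max_{j\le2K}\Big|\sum_{i\le j}X(\xi_i)\Big|^2
+\max_{j\le2K}\rad(\xi_j)^2\Big]\le CK^{1-2/\alpha}\to0 .
$$
So $r_n^{-1}\hat\gamma_{\lfloor nv\rfloor}$ differs by a uniformly small amount from a
nondecreasing time change of the preceding process. By \eqref{e:lln} this time change
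tends uniformly to the identity, so the limit is unchanged. By \eqref{e:tv}, the
asserted convergence holds on $[0,1-2\delta]$ for every $\delta$.

Finally, $\Q_n$ is invariant under reversal. Hence the rescaled process of increments
on $[1/4,1]$ converges as well, which gives tightness on $[0,1]$. For the same reason,
the rescaled oscillation on $[1-2\delta,1]$ tends to zero in probability as
$n\to\infty$ and then $\delta\to0$. This identifies the limit on $[0,1]$. \qed

\small
\begin{thebibliography}{99}

\bibitem{BBS} R. Bauerschmidt, D. C. Brydges and G. Slade: Logarithmic correction for
the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation
group analysis. {\em Comm. Math. Phys.} {\bf 337} (2015), 817--877.

\bibitem{B} K. Bogdan: The boundary Harnack principle for the fractional Laplacian.
{\em Studia Math.} {\bf 123} (1997), 43--80.

\bibitem{BKK} K. Bogdan, T. Kulczycki and M. Kwa\'snicki: Estimates and structure of
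$\alpha$-harmonic functions. {\em Probab. Theory Related Fields} {\bf 140} (2008),
345--381.

\bibitem{BS} D. Brydges and T. Spencer: Self-avoiding walk in 5 or more dimensions.
{\em Comm. Math. Phys.} {\bf 97} (1985), 125--148.

\bibitem{CS} L.-C. Chen and A. Sakai: Critical two-point functions for long-range
statistical-mechanical models in high dimensions. {\em Ann. Probab.} {\bf 43} (2015),
639--681.

\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade: A random walk
approach to high-dimensional critical phenomena. Preprint, arXiv:2605.21438.

\bibitem{FMN} M. E. Fisher, S.-k. Ma and B. G. Nickel: Critical exponents for
long-range interactions. {\em Phys. Rev. Lett.} {\bf 29} (1972), 917--920.

\bibitem{HS} T. Hara and G. Slade: Self-avoiding walk in five or more dimensions. I.
The critical behaviour. {\em Comm. Math. Phys.} {\bf 147} (1992), 101--136.

\bibitem{He} M. Heydenreich: Long-range self-avoiding walk converges to
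$\alpha$-stable processes. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 47}
(2011), 20--42.

\bibitem{HHS} M. Heydenreich, R. van der Hofstad and A. Sakai: Mean-field behavior for
long- and finite range Ising model, percolation and self-avoiding walk.
{\em J. Stat. Phys.} {\bf 132} (2008), 1001--1049.

\bibitem{H19} T. Hutchcroft: Self-avoiding walk on nonunimodular transitive graphs.
{\em Ann. Probab.} {\bf 47} (2019), 2801--2829.

\bibitem{H1} T. Hutchcroft: Critical long-range percolation I: High effective
dimension. Preprint, 2025.

\bibitem{H3} T. Hutchcroft: Critical long-range percolation III: The upper critical
dimension. Preprint, 2025.

\bibitem{Ka} O. Kallenberg: {\em Foundations of Modern Probability}, 2nd ed.
Springer, 2002.

\bibitem{KSV} P. Kim, R. Song and Z. Vondra\v{c}ek: Martin boundary for some symmetric
L\'evy processes. arXiv preprint, May 2014.

\bibitem{L89} G. F. Lawler: The infinite self-avoiding walk in high dimensions.
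{\em Ann. Probab.} {\bf 17} (1989), 1367--1376.

\bibitem{L91} G. F. Lawler: {\em Intersections of Random Walks}. Birkh\"auser, 1991.

\bibitem{L95} G. F. Lawler: The logarithmic correction for loop-erased walk in four
dimensions. {\em J. Fourier Anal. Appl.}, Kahane special issue (1995), 347--361.

\bibitem{MS} N. Madras and G. Slade: {\em The Self-Avoiding Walk}. Birkh\"auser, 1993.

\bibitem{Sa} K. Sato: {\em L\'evy Processes and Infinitely Divisible Distributions}.
Cambridge University Press, 1999.

\bibitem{Sl} G. Slade: Critical exponents for long-range $O(n)$ models below the upper
critical dimension. {\em Comm. Math. Phys.} {\bf 358} (2018), 343--436.

\end{thebibliography}
\end{document}
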